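\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}

\numberwithin{equation}{section}
\newcommand{\res}{\upharpoonright}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\Sub}{\operatorname{Sub}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cK}{\mathcal{K}}

\begin{document}

\begin{abstract}
We classify the ergodic invariant random subgroups and the indecomposable characters of
the alternating full group of an arbitrary minimal groupoid of germs on a compact or locally
compact Cantor space, and of every group lying between it and the topological full group.
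\end{abstract}

\title[Invariant random subgroups and characters]{Invariant random subgroups and characters
of full groups of minimal groupoids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction} \label{S:intro}

A countable group $G$ acts by conjugation on the compact space $\Sub_G$ of its subgroups, and
the invariant Borel probability measures for this action are the {\em invariant random
subgroups}, or IRS's, of $G$. Examples include the Dirac measure $\delta_N$ at a normal
subgroup $N$, and the {\em stabilizer distribution\/} of a probability measure preserving
action, which is the law of the stabilizer of a random point.

Thomas and Tucker-Drob \cite{tt1} found all of the ergodic IRS's of the strictly diagonal
limits $\bigcup_n \Sym(X_n)$, where $X_n = [k_0] \times \dots \times [k_n]$ and
$[k] = \{0, \dots, k-1\}$. Apart from $\delta_1$, each is obtained by choosing finitely many
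independent uniform points of the Cantor set $\prod_n [k_n]$ and taking their stabilizer,
either in the whole group or in $\bigcup_n \Alt(X_n)$. They later treated all inductive limits
of finite alternating groups \cite{tt2}, and Dudko-Medynets \cite{dm3} treated the simple full
groups of Bratteli diagrams with finitely many ergodic measures. Zheng \cite{z} obtained the
analogous list for the derived subgroups of the topological full groups of minimal
$\mathbb{Z}^d$-actions, and asked whether it remains correct for the alternating full group of
every minimal groupoid of germs. In this paper, we will deal with all such groupoids, with no
assumption of amenability, comparison, freeness or compactness.

Throughout, $X$ is a nonempty second countable, locally compact, totally disconnected Hausdorff
space without isolated points. We fix a countable set $\cS$ of homeomorphisms between compact
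open subsets of $X$, which contains the identity map $1_U$ of each compact open set $U$, and
which is closed under composition, inversion, and unions of two maps with disjoint domains and
disjoint ranges. The germs $[b]_x$, for $b \in \cS$ and $x \in \dom b$, form a {\em groupoid of
germs\/} $\cG$, which need not be Hausdorff. We assume that $\cG$ is {\em minimal}, i.e.\ that
every orbit is dense. The {\em isotropy group\/} $I_x$ consists of the germs with source and
range $x$. A measure on $X$ is {\em invariant\/} if it is preserved by every $b \in \cS$; and
$\cG$ is {\em essentially free\/} if $I_x = 1$ almost everywhere for every invariant Radon
measure.

The {\em topological full group\/} $F$ consists of the compactly supported homeomorphisms of
$X$ whose germs lie in $\cG$. A {\em $3$-cycle\/} is an element $s \in F$ with $s^3 = 1$ which
cyclically permutes three disjoint compact open sets and fixes all other points. The $3$-cycles
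generate the {\em alternating full group\/} $A \trianglelefteq F$ of Nekrashevych \cite{nek},
which is simple. From now on, $G$ is any group such that
\[
A \leqslant G \leqslant F, \qquad \text{and} \qquad Q = G/A.
\]
(If isolated points were allowed, then minimality would force $X$ to be discrete. This gives the
finitary permutation groups, for which see Thoma \cite{th} and Vershik \cite{v2}.)

Call a closed set $K \subseteq X$ {\em sparse\/} if it meets each compact set in a finite set
and each orbit in at most one point. Its pointwise stabilizer $G_K$ admits the homomorphism
\[
\rho_K : G_K \to \Lambda_K = Q \times \bigoplus_{x \in K} I_x, \qquad
\rho_K(g) = \big( gA, ([g]_x)_{x \in K} \big),
\]
which turns out to be surjective. Consider the pairs $(K,L)$, where $K$ is sparse and
$L \leqslant \Lambda_K$. An element $g \in G$ acts on such a pair by moving $K$ to $gK$ and
conjugating $L$ by $gA$ and the germs of $g$ along $K$. We will see that
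$(K,L) \mapsto \rho_K^{-1}(L)$ is an equivariant bijection onto a Borel subset of $\Sub_G$, and
we give the set of pairs the corresponding Borel structure.

\begin{Def} \label{D:adm}
A family $(\lambda, (\mu_i))$ is {\em admissible\/} if $\lambda$ is an invariant Radon measure
which dominates no nonzero finite invariant measure, and $(\mu_i)$ is a countable, possibly
finite or empty, unordered list of ergodic invariant probability measures such that
$\sum_i \mu_i$ is finite on compact sets. Repetitions are allowed. We write
$m_{\lambda,(\mu_i)}$ for the law of the union of a Poisson process of intensity $\lambda$ and
points $x_i$ of law $\mu_i$, all independent.
\end{Def}

If $X$ is compact, then admissibility just means that $\lambda = 0$ and that the list is finite.

\begin{Thm} \label{T:irs}
With the above notation, the following statements hold.
\begin{enumerate}
\item[(a)] The ergodic IRS's of $G$ are $\delta_1$ and the laws of $\rho_K^{-1}(L)$, where
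$(K,L)$ is a random pair whose law is $G$-invariant and ergodic.
\item[(b)] For each such random pair, the law of $K$ is $m_{\lambda,(\mu_i)}$ for a unique
admissible family; and every admissible family occurs.
\item[(c)] If $I_x = 1$ for $(\lambda + \sum \mu_i)$-a.e.\ $x$, then the ergodic invariant
pairs in which $K$ has law $m_{\lambda,(\mu_i)}$ are exactly those in which $L$ is independent
of $K$ and its law is an ergodic IRS of $Q$.
\end{enumerate}
\end{Thm}

For a strictly diagonal limit, the isotropy is trivial, there is a unique invariant probability
measure and $|Q| \leq 2$; and so we recover the main theorem of \cite{tt1}. When isotropy is
present, Theorem \ref{T:irs} reduces the problem to the invariant choice of a subgroup of
$\Lambda_K$. This choice can produce new IRS's, and the answer to Zheng's question is as follows.

\begin{Cor} \label{C:zheng}
Suppose that $X$ is compact. Then $\cG$ is essentially free if and only if the ergodic IRS's
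of $A$ are precisely $\delta_1$ and the stabilizer distributions of the actions
$A \curvearrowright (X^k, \mu_1 \times \dots \times \mu_k)$, where $k \geq 0$ and the $\mu_i$
are ergodic invariant probability measures.
\end{Cor}

Our proof goes through the characters of $G$, which we will also classify. Recall that a
{\em character\/} is a positive definite class function $\chi$ with $\chi(1) = 1$, and that
$\chi$ is {\em indecomposable\/} if it is an extreme point of the set of characters. Each IRS
$\nu$ has the associated character $\chi_\nu(g) = \nu(\{ H \mid g \in H \})$, and
$\chi_{\reg}$ denotes the character associated with $\delta_1$.

Identify each $b \in \cS$ with the indicator function of its set of germs, and let $R$ be the
complex span of these functions. This is a $*$-algebra under convolution, in which $bc$ is the
composition and $b^* = b^{-1}$. A {\em trace\/} is a linear functional $t$ on $R$ such that
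$t(a^*a) \geq 0$ and $t(aa') = t(a'a)$. Its {\em mass\/} is
$\|t\| = \sup_U t(1_U) \in [0,\infty]$, and a {\em tracial state\/} is a trace of mass $1$. We
call $t$ {\em purely unbounded\/} if there is no nonzero trace $u$ of finite mass such that
$t - u$ is a trace. (Thus $0$ is purely unbounded.) For $g \in F$, we write $g - 1$ for the
element $(g \res W) - 1_W \in R$, where $W$ is any compact open set outside of which $g$ is the
identity.

\begin{Thm} \label{T:char}
The indecomposable characters of $G$ are $\chi_{\reg}$ and the functions
\begin{equation} \label{E:char}
\chi(g) = \psi(gA)\; e^{\,t(g-1)} \prod_i \big( 1 + \tau_i(g-1) \big),
\end{equation}
where $\psi$ is an indecomposable character of $Q$, $t$ is a purely unbounded trace, and
$(\tau_i)$ is a countable, possibly finite or empty, unordered list of extreme tracial states
with $\sum_i \tau_i(1_U) < \infty$ for every compact open $U$. These parameters are uniquely
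determined by $\chi$.
\end{Thm}

When $X$ is compact, \eqref{E:char} becomes $\chi(g) = \psi(gA)\,\tau_1(g) \cdots \tau_k(g)$,
where the $\tau_i$ are extreme tracial states of the full $C^*$-algebra of $\cG$.

\begin{Cor} \label{C:free}
If $\cG$ is essentially free, then the indecomposable characters of $G$ are $\chi_{\reg}$ and
the functions
\[
\psi(gA)\; e^{-\lambda(X \smallsetminus \Fix(g))} \prod_i \mu_i(\Fix(g)),
\]
where $\psi$ is an indecomposable character of $Q$ and $(\lambda,(\mu_i))$ is admissible.
Moreover, $\nu \mapsto \chi_\nu$ is a bijection from the ergodic IRS's of $A$ onto the
indecomposable characters of $A$.
\end{Cor}

The closest earlier result is that of Dudko-Medynets \cite{dm4}, who, extending \cite{lp,dm1},
classified the characters of the topological and AF full groups of minimal $\mathbb{Z}$-actions
and of their derived subgroups. They conjectured that the same classification holds for minimal
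almost finite systems. Such systems are essentially free \cite{m1} and satisfy $[F,F] = A$,
since $[F,F]$ is simple \cite{m2}; so Corollary \ref{C:free} confirms this. Our theorems also
show that if there is no nonzero invariant Radon measure, then $A$ has only the two trivial
ergodic IRS's and indecomposable characters; compare \cite{dm2,gt} for purely infinite
groupoids. A correspondence between IRS's and characters was suggested by Vershik \cite{v1},
and was established by Thomas \cite{t} for the inductive limits of finite alternating groups
other than $\Alt(\mathbb{N})$. In Section \ref{S:example}, we will see that it breaks down for a
simple locally finite alternating full group whose ergodic IRS's are indexed by binary linear
codes.

Several ingredients come from earlier work. The projections $P_U$ of Section \ref{S:random}
are those used in \cite{dm1,dm4}. Lemma \ref{L:flip} is an analog for characters of Zheng's
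double commutator lemma for IRS's; and when $X$ is compact, the inclusion \eqref{E:zheng} below
is a theorem of hers \cite{z}. The description of traces in Lemma \ref{L:field} is due to
Neshveyev \cite{nes}, and the limiting argument in Section \ref{S:charproof} follows the method
of Vershik-Kerov \cite{vk}. IRS's of Poisson type already occur in \cite{tt2}, and products of
traces occur in the work of Enomoto-Izumi \cite{ei} on characters of unitary groups.

The paper is arranged as follows. Section \ref{S:full} collects some facts about alternating
full groups, and Section \ref{S:outline} sketches the main argument. In Section \ref{S:random},
we will attach a random closed set to each character; and in Section \ref{S:traces}, we will
discuss traces. Theorems \ref{T:char} and \ref{T:irs} are proved in Sections \ref{S:charproof}
and \ref{S:irsproof}, and Section \ref{S:example} contains the example.

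\section{Alternating full groups} \label{S:full}

For each open $U \subseteq X$, let $A(U)$ be the group generated by the $3$-cycles supported in
$U$. Thus $gA(U)g^{-1} = A(gU)$ for $g \in F$, and $A(U)$ commutes with $A(V)$ if
$U \cap V = \emptyset$. Note that each orbit meets each nonempty open set in an infinite set.

Suppose that the $3$-cycle $s$ cyclically permutes $U_1$, $U_2$, $U_3$, and that
$N \subseteq U_1$ is compact open. The {\em piece of $s$ over $N$\/} is the $3$-cycle which
agrees with $s$ on $N \cup sN \cup s^2N$ and is the identity elsewhere. A finite partition of
$U_1$ expresses $s$ as a product of commuting pieces. Hence, by compactness, $s$ belongs to a
subgroup $\Gamma$ provided that for each $x \in U_1$, the pieces over all subsets of some
neighborhood of $x$ belong to $\Gamma$. We will refer to these as the {\em small pieces at $x$}.

\begin{Lem} \label{L:trans}
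If $\gamma_1, \dots, \gamma_n \in \cG$ have distinct sources $x_i$ and distinct ranges $y_i$,
all lying in the open set $U$, then there exists $g \in A(U)$ with $[g]_{x_i} = \gamma_i$ for
all $i$.
\end{Lem}

\begin{proof}
Let $\gamma$ be a germ from $x$ to $y \neq x$, where $x, y \in U$, and let $E$ be a finite set
containing neither point. Using a third point of the orbit, we obtain a $3$-cycle in
$A(U \smallsetminus E)$ whose germ at $x$ is $\gamma$. Now choose distinct points $z_i \in U$,
different from all $x_j$ and $y_j$, with $z_i$ in the orbit of $x_i$, and factor $\gamma_i$
through $z_i$. Move the $x_i$ to the $z_i$ one at a time, and then the $z_i$ to the $y_i$,
always taking $E$ to be the current positions of the other $n-1$ points.
\end{proof}

\begin{Lem} \label{L:gen}
If $U$, $V$ are open and $U \cap V \neq \emptyset$, then
$\langle A(U), A(V) \rangle = A(U \cup V)$.
\end{Lem}

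\begin{proof}
Let $s$ be a $3$-cycle supported in $U \cup V$ and let $sx \neq x$. By Lemma \ref{L:trans}, some
$g \in A(V)$ moves those of $x$, $sx$, $s^2x$ which lie in $V$ into $U \cap V$. The others lie
in $U$ and are fixed by $g$. Hence $g$ conjugates the small pieces of $s$ at $x$ into $A(U)$.
\end{proof}

\begin{Lem} \label{L:nofd}
Every finite-dimensional unitary representation of $A(U)$ is trivial. In particular, $A(U)$ has
no proper subgroups of finite index.
\end{Lem}

\begin{proof}
Consider a representation of dimension $n$, and let $d = 3(n+1)$. Let $s$ be a $3$-cycle
supported in $U$ and let $sx \neq x$. Using $d-3$ further points of the orbit of $x$, we see that
each nontrivial small piece of $s$ at $x$ lies in a copy of $\Alt(d)$ inside $A(U)$. This simple
group contains $(\mathbb{Z}/3)^{n+1}$, which has no faithful representation of dimension $n$.
So the small pieces, and hence $s$, lie in the kernel.
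\end{proof}

\begin{Lem} \label{L:kernel}
Let $K$ be sparse.
\begin{enumerate}
\item[(a)] Let $q \in Q$, and for each $x \in K$, let $\gamma_x$ be a germ with source $x$, all
but finitely many being identity germs. Then some $g \in G$ satisfies $gA = q$ and
$[g]_x = \gamma_x$ for all $x \in K$. In particular, $\rho_K$ is surjective.
\item[(b)] The kernel of $\rho_K$ is $A(X \smallsetminus K)$.
\end{enumerate}
\end{Lem}

\begin{proof}
(a) Let $g_0A = q$, and let $W$ be a compact open set which supports $g_0$ and contains the
sources and ranges of the nonidentity $\gamma_x$. By Lemma \ref{L:trans}, some $h \in A(W)$ has
germ $\gamma_x [g_0]_x^{-1}$ at $g_0x$ for each $x \in K \cap W$. Let $g = hg_0$.

(b) Clearly $A(X \smallsetminus K) \leqslant \ker \rho_K$. Conversely, suppose that
$g = s_n \cdots s_1$ is a product of $3$-cycles and has trivial germs along $K$. Let $W$ be a
nonempty compact open set supporting all of the $s_i$, and let $K_0 = K \cap W$ and
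$K_i = s_i \cdots s_1 K_0$. Choose a nonempty compact open $D \subseteq W$ which misses the
finite set $\bigcup_i \langle s_i \rangle K_{i-1}$. Then we can write $s_i = p_i r_i$, where
$p_i$, $r_i$ are pieces of $s_i$ with $p_i \in A(W \smallsetminus D)$ and
$r_i \in A(W \smallsetminus K_{i-1})$. Let $h_i = p_i \cdots p_1$. Then $h_iK_0 = K_i$ and
\[
g = h_n \,(h_{n-1}^{-1} r_n h_{n-1}) \cdots (h_1^{-1} r_2 h_1)\, r_1 .
\]
Every factor after $h_n$ lies in $A(W \smallsetminus K_0)$. Hence $h_n$ has trivial germs along
$K_0$, and it remains to show that $h_n \in A(W \smallsetminus K_0)$. The interior $O$ of
$W \cap \Fix(h_n)$ contains $K_0 \cup D$, and so some $f \in A(O)$ satisfies
$fK_0 \subseteq D$. Since $f$ commutes with $h_n \in A(W \smallsetminus D)$, we obtain that
$h_n = f^{-1}h_nf \in A(W \smallsetminus f^{-1}D) \leqslant A(W \smallsetminus K_0)$.
\end{proof}

Let $\cK$ be the space of closed subsets of $X$. Its standard Borel structure is generated by
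the sets $[U] = \{ K \in \cK \mid K \cap U = \emptyset \}$, where $U$ is compact open.

\begin{Lem} \label{L:sparse}
If $m$ is an $A$-invariant probability measure on $\cK$, then $m$-a.e.\ $K$ is either sparse or
equal to $X$.
\end{Lem}

\begin{proof}
Suppose that $K \neq X$ has an accumulation point. Then by minimality, there is a $3$-cycle $s$,
permuting sets $U_1$, $U_2$, $U_3$, such that $K \cap U_1$ is infinite and $K \in [U_2]$. As
there are only countably many $3$-cycles, we can fix $s$ and show that this event is null. For a
finite clopen partition $\mathcal{P}$ of $U_1$, let $E_{\mathcal{P},n}$ be the event that $K$
meets $N \cup sN \cup s^2N$ for at least $n$ sets $N \in \mathcal{P}$. It is invariant under the
group $(\mathbb{Z}/3)^{\mathcal{P}}$ generated by the corresponding pieces. If $h$ is a uniform
element of this group and $K \in E_{\mathcal{P},n}$, then each of these $n$ sets independently
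contributes a point to $hK \cap U_2$ with probability at least $1/3$. Hence
$m(E_{\mathcal{P},n} \cap [U_2]) \leq (2/3)^n$. Along a refining sequence of partitions with mesh
tending to $0$, the events $E_{\mathcal{P},n}$ increase, and their union contains every $K$ such
that $K \cap U_1$ is infinite. Now let $n \to \infty$.

Thus a.e.\ $K \neq X$ meets each compact set in a finite set. Let $b \in \cS$ have disjoint
domain and range, both contained in a compact open set $W$, and let $k \in \mathbb{N}$. Then
\[
\Theta(E) = \int_{|K \cap W| \leq k} |E \cap (K \times K)| \, dm(K)
\]
is a finite $A(W)$-invariant measure on $W \times W$, and it suffices to show that the graph of
$b$ is $\Theta$-null. Fix $n$. For each $x \in \dom b$, there are
$h_1, \dots, h_n \in A(W \smallsetminus \{x\})$ which send $bx$ to distinct points. If $N$ is a
compact open subset of a small enough neighborhood of $x$, then the translates of the graph of
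$b \res N$ by the $h_j$ are disjoint subsets of $N \times W$; so this graph has measure at most
$\Theta(N \times W)/n$. Summing over a partition of $\dom b$, the graph of $b$ has measure at
most $\Theta(W \times W)/n$.
\end{proof}

\section{An outline of the proofs} \label{S:outline}

The method of \cite{tt1} is to approximate by finite subgroups, and in general this is not
available. Instead, given a character $\chi$ of $G$, we will consider the projections $P_U$ onto
the $A(U)$-fixed vectors in its GNS representation. The main point is the identity
$P_UP_V = P_{U \cup V}$, which allows us to regard $P_U$ as the event that a random closed set
$K$ misses $U$. By Lemma \ref{L:sparse}, either $K = X$ or $K$ is sparse. A computation with
matrix units will show that the first case contributes only the regular character. In the second
case, Lemma \ref{L:kernel} will allow us to express $\chi$ as an average of characters of the
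groups $\Lambda_K$.

Next suppose that $K$ has exactly $k$ points in a compact open set $W$. These points lie in
distinct orbits and so can be moved independently. This produces a trace on a $k$-fold tensor
product, and every such trace is an average of products of traces. Letting $W$ exhaust $X$ will
give the formula \eqref{E:char}, and a variance computation will show that the characters in
Theorem \ref{T:char} are indecomposable. Finally, Theorem \ref{T:irs} will follow by applying
these results to the characters $\chi_\nu$.

\section{The random closed set of a character} \label{S:random}

In this section, $U$, $V$ and $D$ are compact open sets. Let $\chi$ be a character of $G$ with
GNS representation $\pi$, and let $M = \pi(G)''$. Then $M$ has a faithful normal tracial state
$\tr$ with $\tr(\pi(g)) = \chi(g)$. Let $M_U = \pi(A(U))''$, and let $P_U$ be the projection onto
the $A(U)$-fixed vectors. This is a central projection of $M_U$. Clearly
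$\pi(g)P_U\pi(g)^{-1} = P_{gU}$, and $P_U \geq P_V$ if $U \subseteq V$, and $P_U$ commutes with
$P_V$ if $U \cap V = \emptyset$. The projection $z = \bigvee_{U \neq \emptyset} P_U$ is central
in $M$.

\begin{Lem} \label{L:flip}
If $g \in G$ satisfies $gU \cap U = \emptyset$ and $y \in M$ commutes with $M_U$, then
$\tr(\pi(g)\,y\,(1-P_U)) = 0$. In particular, $\tr(\pi(g)(1-z)) = 0$ for all $g \neq 1$.
\end{Lem}

\begin{proof}
A finite von Neumann algebra of type $\mathrm{I}$ has a separating family of finite-dimensional
representations. So by Lemma \ref{L:nofd}, the algebra $M_U(1-P_U)$ has no type $\mathrm{I}$
summand. Hence for each $n$, it contains matrix units $(e_{ij})_{i,j \leq n}$ with
$\sum_i e_{ii} = 1 - P_U$. Let $u = \pi(g)$. The matrix units $f_{ij} = ue_{ij}u^* \in M_{gU}$
commute with $M_U$, and so $w = \sum_{i,j} e_{ij}f_{ji}$ is self-adjoint and $w^2$ is a
projection. Since
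\[
n \tr(uy(1-P_U)) = \sum_{i,j} \tr(uy\,e_{ji}e_{ij}) = \sum_{i,j} \tr(e_{ij}\,u\,e_{ji}\,y)
= \tr(wuy),
\]
we have that $|\tr(uy(1-P_U))| \leq \|y\|/n$ for every $n$. For the last statement, choose
$U \neq \emptyset$ with $gU \cap U = \emptyset$ and let $y = 1-z$.
\end{proof}

\begin{Lem} \label{L:small}
For each $\varepsilon > 0$, there exists $D \neq \emptyset$ with $\tr(z - P_D) < \varepsilon$.
\end{Lem}

\begin{proof}
For $x \in X$, the projections $P_D$ increase to a projection $P_x \leq z$ as $D$ shrinks through
the neighborhoods of $x$. It is enough to show that $P_x = z$. The projections $P_y$, for $y$ in
the orbit $O$ of $x$, commute with each other. By Lemma \ref{L:trans}, the trace of a product of
$n$ of them, with distinct indices, depends only on $n$. Hence $\bigwedge_{y \in Y} P_y$ has the
same trace for every infinite $Y \subseteq O$, and so is equal to $\bigwedge_{y \in O} P_y$. If
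$U \neq \emptyset$, then taking $Y = O \cap U$, we obtain that
$P_U \leq \bigwedge_{y \in Y} P_y \leq P_x$.
\end{proof}

\begin{Lem} \label{L:mult}
$P_UP_V = P_{U \cup V}$ for all $U$, $V$.
\end{Lem}

\begin{proof}
First suppose that $U$, $V$ are disjoint and nonempty, and let $p = P_UP_V$. Then
$P_{U \cup V} \leq p \leq z$. Let $D$ be given by Lemma \ref{L:small}. Replacing $D$ by a
translate does not change $\tr(P_D)$, and so by Lemma \ref{L:trans}, we can suppose that $D$
meets both $U$ and $V$. By Lemma \ref{L:gen}, the groups $A(U)$, $A(D)$, $A(V)$ generate
$A(U \cup D \cup V)$, and hence $p \wedge P_D \leq P_{U \cup V}$. Therefore
\[
\tr(P_{U \cup V}) \geq \tr(p \wedge P_D) = \tr(p) + \tr(P_D) - \tr(p \vee P_D)
> \tr(p) - \varepsilon.
\]
Thus $P_{U \cup V} = p$. The general case follows by considering the disjoint sets
$U \smallsetminus V$, $U \cap V$ and $V \smallsetminus U$.
\end{proof}

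If $f$ is a positive definite function on $G$ with $f(1) = 1$ and $\Gamma \leqslant G$, let
$f^\Gamma(g) = \langle \pi_f(g) P \xi, \xi \rangle$, where $(\pi_f,\xi)$ is the GNS pair of $f$
and $P$ is the projection onto the $\Gamma$-fixed vectors. In particular,
$\chi^{A(U)}(g) = \tr(\pi(g)P_U)$.

\begin{Lem} \label{L:average}
If $f = \int f_\alpha \, dp(\alpha)$ is an average of such functions, then
$f^\Gamma = \int f_\alpha^\Gamma \, dp(\alpha)$. If $f = 1$ on $\Gamma$, then $f^\Gamma = f$;
and if $f$ vanishes outside a subgroup $H$ with $[\Gamma : \Gamma \cap H] = \infty$, then
$f^\Gamma = 0$.
\end{Lem}

\begin{proof}
Let $\kappa$ be a symmetric probability measure with support $\Gamma$. Since $\kappa(1) > 0$,
the spectral theorem shows that $\pi_f(\kappa)^n \to P$ strongly. Thus
$f^\Gamma(g) = \lim_n \sum_h \kappa^{*n}(h) f(gh)$, and the first claim follows by dominated
convergence. If $f = 1$ on $\Gamma$, then $P\xi = \xi$. In the last case, $\pi_f(\Gamma)\xi$
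contains an infinite orthonormal set on which $P$ is constant, and so $P\xi = 0$.
\end{proof}

\begin{Def} \label{D:model}
A {\em model\/} is a pair $(m,\varphi)$, where $m$ is a $G$-invariant probability measure on
$\cK$ and $\varphi : \cK \times G \to \mathbb{C}$ is a Borel function such that for
$m$-a.e.\ $K$:
\begin{enumerate}
\item[(i)] $\varphi(K,\cdot)$ vanishes outside the pointwise stabilizer $G_K$, and restricts to
a character of $G_K$ which is equal to $1$ on $A(X \smallsetminus K)$;
\item[(ii)] $\varphi(hK, hgh^{-1}) = \varphi(K,g)$ for all $g, h \in G$.
\end{enumerate}
\end{Def}

Thus $\varphi(X,\cdot) = \chi_{\reg}$ if $m(\{X\}) > 0$; while if $K$ is sparse, then by Lemma
\ref{L:kernel}, there is a character $\varphi_K$ of $\Lambda_K$ with
$\varphi(K,\cdot) = \varphi_K \circ \rho_K$ on $G_K$. For each model, the function
$\int \varphi(K,\cdot)\,dm(K)$ is a character of $G$, and we call $(m,\varphi)$ a model of this
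character.

\begin{Thm} \label{T:model}
Each character $\chi$ of $G$ has a model $(m_\chi,\varphi_\chi)$, which is unique up to null
sets. If $\chi = \int \chi_\alpha \, dp(\alpha)$ is an average of characters, then for each
$g \in G$, the measure $\varphi_\chi(K,g)\,dm_\chi(K)$ is the corresponding average of the
measures $\varphi_{\chi_\alpha}(K,g)\,dm_{\chi_\alpha}(K)$.
\end{Thm}

\begin{proof}
By Lemma \ref{L:mult}, the $P_U$ generate an abelian von Neumann algebra $B$. Their joint
distribution with respect to $\tr$ concentrates on the $\{0,1\}$-valued functions $e$ with
$e(\emptyset) = 1$ and $e(U \cup V) = e(U)e(V)$. By compactness, these are exactly the functions
$U \mapsto 1_{[U]}(K)$ for $K \in \cK$. Hence we can identify $(B,\tr)$ with $L^\infty(\cK,m)$
for a probability measure $m$, so that $P_U = 1_{[U]}$ and $1 - z = 1_{\{X\}}$. Conjugation by
$\pi(g)$ induces the natural action of $g$, and so $m$ is $G$-invariant.

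Let $E : M \to B$ be the trace preserving conditional expectation, and let
$\varphi(\cdot,g) = E(\pi(g))$. Then $\chi(g) = \int \varphi(K,g)\,dm(K)$. Since $E$ is
equivariant and completely positive and $G$ is countable, for a.e.\ $K$, condition (ii) holds and
$\varphi(K,\cdot)$ is positive definite with $\varphi(K,1) = 1$. If $g \in A(U)$, then
$\pi(g)P_U = P_U$; and it follows that $\varphi(K,\cdot) = 1$ on $A(X \smallsetminus K)$.
Applying $E$ to $\pi(g)P_U = P_{gU}\pi(g)$ for every $U$, we see that $\varphi(K,g) = 0$ unless
$gK = K$. If $K$ is sparse, then $gK = K$ implies that $g \in G_K$. The only other possibility is
that $K = X$, and this is covered by Lemma \ref{L:flip}. Together with (ii), this proves (i).

Now let $(m,\varphi)$ be any model of $\chi$. If $K$ meets $U$, then $A(U) \cap G_K$ has
infinite index in $A(U)$; and otherwise, $\varphi(K,\cdot) = 1$ on $A(U)$. So Lemma
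\ref{L:average} gives
\[
\chi^{A(U)}(g) = \int_{[U]} \varphi(K,g)\,dm(K).
\]
The sets $[U]$ include $\cK$, are closed under intersections, and generate the Borel sets. Hence
both uniqueness and the final statement follow from this formula, Lemma \ref{L:average} and the
monotone class theorem.
\end{proof}

\section{Traces} \label{S:traces}

A {\em field\/} is a pair $(\mu,\zeta)$, where $\mu$ is an invariant Radon measure and
$x \mapsto \zeta_x$ is a measurable assignment of a character of $I_x$ to $\mu$-a.e.\ $x$, which
is equivariant under conjugation by germs. We include a proof of the following result (compare
\cite{nes}) in order to cover our setting.

\begin{Lem} \label{L:field}
The formula
\[
t(a) = \int \sum_{\gamma \in I_x} a(\gamma)\,\zeta_x(\gamma) \, d\mu(x)
\]
defines a bijection between the fields, up to null sets, and the traces.
\end{Lem}

\begin{proof}
Let $(\mu,\zeta)$ be a field. The integrand for $a^*a$ is
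\begin{equation} \label{E:pos}
\sum_y \sum_{\gamma, \gamma' : x \to y}
\overline{a(\gamma)}\,a(\gamma')\,\zeta_x(\gamma^{-1}\gamma') \geq 0.
\end{equation}
If $b, c \in \cS$, then $c$ maps $\Fix(bc)$ onto $\Fix(cb)$, preserves $\mu$, and conjugates the
germs of $bc$ to those of $cb$. Hence $t(bc) = t(cb)$.

Conversely, if $t$ is a trace, then $\mu(U) = t(1_U)$ defines an invariant Radon measure. By the
Cauchy-Schwarz inequality, $|t(b1_U)| \leq \mu(U \cap \dom b)$ for $b \in \cS$. So there is a
unique $f_b \in L^\infty(\mu)$ such that $t(b1_U) = \int_U f_b \, d\mu$ for all compact open $U$.
If $bU \cap U = \emptyset$, then $t(b1_U) = t(1_Ub1_U) = 0$; and so $f_b = 0$ a.e.\ outside
$\Fix(b)$. If $b$ and $c$ agree on $U$, then $f_b = f_c$ a.e.\ on $U$. Since $\cS$ is countable,
$\zeta_x([b]_x) = f_b(x)$ is well defined on $I_x$ for a.e.\ $x$, and $\zeta_x(1) = 1$. It is
positive definite for a.e.\ $x$, since $t(a^*a1_U) = t((a1_U)^*(a1_U)) \geq 0$ for all $a$ and
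$U$. Finally, it is equivariant, and in particular a class function, since
$t(bc1_U) = t(cb1_{cU})$ whenever $U \subseteq \dom c$.
\end{proof}

For a nonempty compact open set $W$, let $R_W = 1_WR1_W$. Given another such set $W'$, minimality
provides $c_1, \dots, c_n \in \cS$ whose domains partition $W'$ and whose ranges lie in $W$.
Every trace satisfies $\theta(a) = \sum_j \theta(c_jac_j^*)$ for $a \in R_{W'}$; and conversely,
this formula extends each trace on $R_W$ to a trace on $R$. Fix a nonempty compact open set
$W_0$. Then for each $a \in R$ and each nonempty compact open $U$, there are constants $C_a$,
$c_U > 0$ such that for every trace $\theta$,
\begin{equation} \label{E:compare}
|\theta(a)| \leq C_a\,\theta(1_{W_0}) \qquad \text{and} \qquad
\theta(1_U) \geq c_U\,\theta(1_{W_0}).
\end{equation}

Since $R_{W_0}$ is spanned by partial isometries, its tracial states are those of its enveloping
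$C^*$-algebra. Hence the set $\Delta$ of traces with $\theta(1_{W_0}) = 1$ is a metrizable
Choquet simplex \cite[Theorem 3.1.18]{sa}. Thus each trace $\sigma$ is equal to
$\int \theta \, d\beta_\sigma(\theta)$ for a unique finite measure $\beta_\sigma$ on the extreme
points of $\Delta$. The map $\sigma \mapsto \beta_\sigma$ is Borel \cite[Section 11]{ph}, and so
by uniqueness, it commutes with sums and averages. Since
$\|\sigma\| = \int \|\theta\| \, d\beta_\sigma$, a trace $\sigma$ is purely unbounded if and only
if $\|\theta\| = \infty$ for $\beta_\sigma$-a.e.\ $\theta$. Also, the extreme tracial states are
the traces $\theta/\|\theta\|$, where $\theta \in \Delta$ is extreme and $\|\theta\| < \infty$.

\begin{Def} \label{D:param}
A {\em parameter\/} is a triple $\omega = (\psi, t, (\tau_i))$, where $\psi$ is any character of
$Q$, $t$ is any trace, and the $\tau_i$ are countably many nonzero traces of mass at most $1$
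with $\sum_i \tau_i(1_{W_0}) < \infty$. Let $\chi_\omega$ be the function \eqref{E:char}, and let
$\sigma_\omega = t + \sum_i \tau_i$. We call $\omega$ {\em reduced\/} if it satisfies the
conditions of Theorem \ref{T:char}.
\end{Def}

We can write down a model of $\chi_\omega$. Let $(\lambda,\zeta^0)$ and $(\mu_i,\zeta^i)$,
$i \geq 1$, be the fields of $t$ and the $\tau_i$. Independently, take a Poisson process of
intensity $\lambda$, whose points are labeled $0$; and for each $i$, take a point labeled $i$,
which is present with probability $\|\tau_i\|$ and is distributed according to $\mu_i$. Let $K$
be the set of all these points, and let $\ell(x)$ be the label of $x \in K$. Invariant Radon
measures have no atoms, orbits are countable, and $\lambda + \sum \mu_i$ is finite on compact
sets. So $K$ is almost surely sparse. Let
\[
\Phi(g) = \psi(gA) \prod_{x \in K} \zeta_x^{\ell(x)}([g]_x) \quad \text{ for } g \in G_K,
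\]
and let $\Phi(g) = 0$ otherwise. Then the law of $K$, together with
$\varphi(K,g) = \mathbb{E}[\,\Phi(g) \mid K\,]$, is a model. By independence and the formula
$\mathbb{E} \prod_x f(x) = \exp \int (f-1)\,d\lambda$ for the Poisson process, we have that
$\mathbb{E}[\Phi(g)] = \chi_\omega(g)$. In particular, $\chi_\omega$ is a character, and
$\chi_\omega \neq \chi_{\reg}$.

Suppose that $\chi$ is a character whose model $(m,\varphi)$ satisfies
$\int |K \cap U|^2\,dm < \infty$ for each compact open $U$. For $q \in Q$ and $a \in R$, define
\begin{align*}
M_0^\chi(q) &= \int \varphi_K(q)\,dm(K), \\
M_1^\chi(a) &= \int \sum_{x \in K} \sum_{\gamma \in I_x} a(\gamma)\,\varphi_K(\gamma)\,dm(K), \\
M_2^\chi(a) &= \int \sum_{x \neq y \in K} \ \sum_{\gamma \in I_x,\, \gamma' \in I_y}
a(\gamma)\,a(\gamma')\,\varphi_K(\gamma\gamma')\,dm(K).
\end{align*}

\begin{Lem} \label{L:moments}
If such a character $\chi$ is an average $\int \chi_\alpha\,dp(\alpha)$, then
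$M_j^\chi = \int M_j^{\chi_\alpha}\,dp(\alpha)$ for $j = 0,1,2$. If $\chi = \chi_\omega$, then
\[
M_0^\chi = \psi, \qquad M_1^\chi = \sigma_\omega, \qquad
M_2^\chi(a) = \sigma_\omega(a)^2 - \sum_i \tau_i(a)^2.
\]
\end{Lem}

\begin{proof}
Since $\rho_K$ is surjective and $G$ is countable, each of the three integrands can be written as
$\sum_{g \in G} n(K,g)\,\varphi(K,g)$, where $n$ is a Borel function which does not depend on the
model and $\sum_g |n(K,g)| \leq C(1 + |K \cap U|^2)$ for suitable $C$ and $U$. So the first
statement follows from Theorem \ref{T:model} and Fubini's theorem. For the second, use the above
model of $\chi_\omega$. The Poisson process has first and second factorial moment measures
$\lambda$ and $\lambda \times \lambda$, and hence
\[
M_2^\chi(a) = t(a)^2 + 2\,t(a) \sum_i \tau_i(a) + \sum_{i \neq j} \tau_i(a)\tau_j(a). \qedhere
\]
\end{proof}

\section{The proof of Theorem \ref{T:char}} \label{S:charproof}

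The model of $\chi_{\reg}$ has $m = \delta_X$, and so Theorem \ref{T:model} implies that
$\chi_{\reg}$ is indecomposable. Let $\chi \neq \chi_{\reg}$ be an indecomposable character with
model $(m,\varphi)$. Since $\{X\}$ is an invariant event, $m(\{X\}) = 0$, and so $K$ is almost
surely sparse. For each nonempty compact open $W$, let $G(W)$ be the group of elements of $G$
which are the identity outside $W$. A {\em $W$-product\/} is a function on $G(W)$ of the form
\[
g \mapsto \psi(gA) \prod_{i=1}^k \big( 1 + \theta_i(g-1) \big),
\]
where $k \geq 0$, $\psi$ is a character of $Q$, and the $\theta_i$ are traces with
$\theta_i(1_W) \leq 1$. Since $1 + \theta(g-1) = (1 - \theta(1_W)) + \theta(g \res W)$, each
$W$-product is a character of $G(W)$.

\begin{Lem} \label{L:local}
The restriction of $\chi$ to $G(W)$ is an average of $W$-products.
\end{Lem}

\begin{proof}
Fix $k \geq 0$. Let $\Omega_k$ be the space of pairs $(K,\bar{x})$, where $K$ is sparse and
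$\bar{x} = (x_1, \dots, x_k)$ enumerates $K \cap W$ without repetitions. Give $\Omega_k$ the
measure $m_k$ obtained by restricting $m$ to the event $|K \cap W| = k$ and choosing the
enumeration uniformly. Define a linear functional on $\mathbb{C}Q \otimes R_W^{\otimes k}$ by
\[
T_k(q \otimes a_1 \otimes \dots \otimes a_k) = \int_{\Omega_k} \sum_{\gamma_i \in I_{x_i}}
a_1(\gamma_1) \cdots a_k(\gamma_k)\, \varphi_K(q\gamma_1 \cdots \gamma_k)\,dm_k.
\]
Then for all $g \in G(W)$,
\begin{equation} \label{E:sum}
\chi(g) = \sum_{k \geq 0} T_k\big( gA \otimes (g \res W)^{\otimes k} \big).
\end{equation}
The computation \eqref{E:pos}, carried out in the groupoid $Q \times \cG^k$, shows that $T_k$ is
positive.

To see that $T_k$ is tracial, let $c = q \otimes c_1 \otimes \dots \otimes c_k$, where the
$c_i \in \cS$ have domain and range in $W$. Consider the partial map on $\Omega_k$ which replaces
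each $x_i$ by $c_ix_i$ and leaves $K \smallsetminus W$ unchanged. As the $x_i$ lie in distinct
orbits, this is a well defined injection on the set where $x_i \in \dom c_i$ for all $i$. By
Lemma \ref{L:kernel}(a), this set splits into countably many Borel parts, on each of which the
map is given by a single $g \in G$ such that $gA = q$, $[g]_{x_i} = [c_i]_{x_i}$, and $g$ has
trivial germs along $K \smallsetminus W$. Hence the map preserves $m_k$; and by Definition
\ref{D:model}(ii), it transports the characters $\varphi_K$ by conjugation by $q$ and the
$[c_i]_{x_i}$. If $b$ is another tensor of the same form, then this change of variables carries
the integral defining $T_k(bc)$ to the integral defining $T_k(cb)$.

The unital algebra $\mathbb{C}Q \otimes R_W^{\otimes k}$ is spanned by partial isometries, and by
Choquet's theorem, $T_k$ is $T_k(1)$ times an average of its extreme tracial states. The GNS
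representation of such a state generates a finite factor. The $k+1$ tensor factors then generate
commuting subalgebras whose centers are central in this factor, and so these subalgebras are also
factors. By the uniqueness of the trace on a finite factor, the state has the form
$\psi \otimes \theta_1 \otimes \dots \otimes \theta_k$. Each $\theta_i$ extends to a trace on $R$
with $\theta_i(1_W) = 1$. Since $\sum_k T_k(1) = 1$, the result follows from \eqref{E:sum}.
\end{proof}

\begin{Lem} \label{L:limit}
There is a parameter $\omega$ such that $\chi = \chi_\omega$.
\end{Lem}

\begin{proof}
Let $W_0 \subseteq W_1 \subseteq \cdots$ be compact open sets with union $X$. Let $C_n$ be the
pointwise closure of the set of functions from $G$ to the closed unit disc whose restriction to
$G(W_n)$ is a $W_n$-product. These compact sets decrease, and their intersection consists of
characters of $G$. By Lemma \ref{L:local}, there is a probability measure on $C_n$ whose
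barycenter agrees with $\chi$ on $G(W_n)$. A weak$^*$ limit point of these measures is supported
on $\bigcap_n C_n$ and has barycenter $\chi$. Since $\chi$ is indecomposable, it follows that
$\chi \in \bigcap_n C_n$. Thus there are $W_n$-products such that for all $g \in G$,
\[
\chi(g) = \lim_{n \to \infty} \psi_n(gA) \prod_i \big( 1 + \theta_{n,i}(g-1) \big).
\]
Order the factors so that $a_{n,i} = \theta_{n,i}(1_{W_0})$ is nonincreasing in $i$, and pad
each list with zeros.

Choose $g \neq 1$ with $\chi(g) \neq 0$, and a nonempty compact open $U$ with
$gU \cap U = \emptyset$. By Lemma \ref{L:field} and \eqref{E:compare}, for large $n$,
\[
|1 + \theta_{n,i}(g-1)| \leq 1 - \theta_{n,i}(1_U) \leq e^{-c_U a_{n,i}}.
\]
Hence there is a constant $C$ such that $\sum_i a_{n,i} \leq C$ for all $n$; and so
$a_{n,i} \leq C/i$. By \eqref{E:compare}, after passing to a subsequence, we can suppose that
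$\psi_n \to \psi$, that $\theta_{n,i} \to \tau_i$ for each $i$, and that
$\sum_i \theta_{n,i} \to \sigma$, all pointwise. Then $\|\tau_i\| \leq 1$ and
$\sum_i \tau_i(1_{W_0}) \leq C$; and
\[
t = \sigma - \sum_i \tau_i = \lim_{j \to \infty} \lim_{n \to \infty} \sum_{i > j} \theta_{n,i}
\]
is a trace. For any fixed $g \in G$ and all large $j$, we have, uniformly in $n$, that
\[
\prod_{i > j} \big( 1 + \theta_{n,i}(g-1) \big)
= \exp \Big( \sum_{i > j} \theta_{n,i}(g-1) + O(1/j) \Big),
\]
since $\sum_{i > j} a_{n,i}^2 \leq C^2/j$. Letting $n \to \infty$ and then $j \to \infty$, we
obtain \eqref{E:char}. Finally, discard those $\tau_i$ which are zero.
\end{proof}

\begin{Lem} \label{L:reduced}
If $\chi_\omega$ is indecomposable, then $\omega$ is reduced.
\end{Lem}

\begin{proof}
By Lemma \ref{L:moments}, $\chi_\omega$ determines $\psi$ and $\sigma_\omega$. The function
$\chi_\omega$ is affine in $\psi$, and so $\psi$ is indecomposable. It is also affine in each
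$\tau_i$, and so $\tau_i$ is a nonzero extreme point of the set of traces of mass at most $1$;
that is, an extreme tracial state. Finally, suppose that $t = t' + r\tau$, where $t'$ is a trace,
$\tau$ is a tracial state and $r > 0$. Since
\[
e^{\,r\tau(g-1)} = \sum_{k \geq 0} e^{-r}\,\frac{r^k}{k!}\, \big( 1 + \tau(g-1) \big)^k,
\]
the character $\chi_\omega$ is a convex combination, with positive coefficients, of characters
$\chi_{\omega_k}$ such that $\sigma_{\omega_k} = t' + k\tau + \sum_i \tau_i$. These are distinct,
which is a contradiction.
\end{proof}

The following lemma completes the proof of Theorem \ref{T:char}.

\begin{Lem} \label{L:extreme}
If $\omega$ is reduced, then $\chi_\omega$ is indecomposable and determines $\omega$.
\end{Lem}

\begin{proof}
Let $\omega = (\psi,t,(\tau_i))$ and $\sigma = \sigma_\omega$. The part of $\beta_\sigma$ on
$\{ \|\theta\| = \infty \}$ is $\beta_t$; and the remainder of $\beta_\sigma$ consists of a mass
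$1/\|\theta\|$ at $\theta$ for each occurrence of $\theta/\|\theta\|$ in the list $(\tau_i)$.
Thus $\omega$ is determined by $\psi$ and $\sigma$, and hence by $\chi_\omega$. Furthermore, for
self-adjoint $a \in R$,
\[
\sum_i \tau_i(a)^2 = d_\sigma(a), \qquad \text{where} \quad
d_\sigma(a) = \int \frac{\theta(a)^2}{\|\theta\|}\,d\beta_\sigma(\theta)
\]
and $1/\infty = 0$. Note that $d_\sigma(a)$ is defined for every trace $\sigma$, lies between $0$
and $C_a^2\,\sigma(1_{W_0})$, and commutes with averages in $\sigma$.

By Choquet's theorem, $\chi_\omega = \int \chi'\,dp(\chi')$ for a probability measure $p$ on the
indecomposable characters. By Theorem \ref{T:model}, $p$ gives no mass to $\chi_{\reg}$. So by
the previous two lemmas, $p$-a.e.\ $\chi'$ has a reduced parameter $\omega'$. Let
$\psi' = M_0^{\chi'}$ and $\sigma' = M_1^{\chi'}$. By Lemma \ref{L:moments},
\[
\psi = \int \psi'\,dp, \qquad \sigma = \int \sigma'\,dp, \qquad
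\sigma(a)^2 - d_\sigma(a) = \int \big( \sigma'(a)^2 - d_{\sigma'}(a) \big)\,dp.
\]
The first equation gives $\psi' = \psi$ almost surely. The second gives
$d_\sigma(a) = \int d_{\sigma'}(a)\,dp$; and then the third shows that the real random variable
$\sigma'(a)$ has variance $0$. Since $R$ is spanned by countably many self-adjoint elements,
$\sigma' = \sigma$ almost surely. Hence $\omega' = \omega$ almost surely, and so $\chi_\omega$ is
indecomposable.
\end{proof}

\section{The proof of Theorem \ref{T:irs}} \label{S:irsproof}

We will first identify the possible laws of $K$.

\begin{Prop} \label{P:process}
The ergodic $G$-invariant probability measures on the set of sparse sets are exactly the measures
$m_{\lambda,(\mu_i)}$ with $(\lambda,(\mu_i))$ admissible, and these are pairwise distinct.
\end{Prop}

\begin{proof}
If $m$ is an invariant measure on the sparse sets, then $m$ and $\varphi(K,g) = 1_{G_K}(g)$ form
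a model. Let $\chi_m$ be its character. By Theorem \ref{T:model}, the affine map
$m \mapsto \chi_m$ is injective.

Suppose that $m$ is ergodic, and write $\chi_m$ as an average of indecomposable characters
$\chi$. By Theorem \ref{T:model}, $m$ is the average of the invariant measures $m_\chi$, and so
$m = m_{\chi_\omega}$ for some reduced $\omega = (\psi,t,(\tau_i))$. Let $(\lambda,\zeta^0)$ and
$(\mu_i,\zeta^i)$ be the fields of $t$ and $\tau_i$. Each $\mu_i$ is ergodic, since otherwise we
could decompose $\tau_i$ by restricting its field to invariant sets. If $\lambda' \leq \lambda$
is a finite invariant measure, then $t$ is the sum of the traces given by $(\lambda',\zeta^0)$
and $(\lambda - \lambda',\zeta^0)$, and so $\lambda' = 0$. Thus $(\lambda,(\mu_i))$ is
admissible, and the construction in Section \ref{S:traces} shows that
$m = m_{\lambda,(\mu_i)}$.

Conversely, let $(\lambda,(\mu_i))$ be admissible and let $m = m_{\lambda,(\mu_i)}$. Let $t$ and
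$\tau_i$ be the traces given by these measures and the trivial characters of the isotropy groups.
Then $t$ is purely unbounded. Also each $\tau_i$ is extreme, because $\mu_i$ is ergodic and $1$
is an extreme point of the unit disc. So $\omega = (1,t,(\tau_i))$ is reduced, and
$\chi_m = \chi_\omega$ is indecomposable. It follows that $m$ is ergodic and determines
$(\lambda,(\mu_i))$.
\end{proof}

The set of fixed points of $A(X \smallsetminus K)$ is $K$. So by Lemma \ref{L:kernel}, the map
$(K,L) \mapsto \rho_K^{-1}(L)$ is an equivariant bijection onto the Borel set of those
$H \in \Sub_G$ such that $\Fix(H)$ is sparse and
\begin{equation} \label{E:zheng}
A(X \smallsetminus \Fix(H)) \leqslant H.
\end{equation}
To prove Theorem \ref{T:irs}(a), we must show that if $\nu$ is an IRS, then $\nu$-a.e.\ $H \neq 1$
lies in this set. Apply Section \ref{S:random} to $\chi_\nu = \int 1_H\,d\nu(H)$. If
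$\Gamma \leqslant G$ has no proper subgroups of finite index, then Lemma \ref{L:average} gives
\[
\chi_\nu^\Gamma(g) = \nu(\{ H \mid g \in H \text{ and } \Gamma \leqslant H \}).
\]
By Lemma \ref{L:nofd}, this applies to $A(U)$ and to $\langle A(U), A(V) \rangle$, where $U$, $V$
are compact open. Hence if $gU \cap U = \emptyset$, then Lemma \ref{L:flip} shows that
\[
\nu(\{ H \mid g \in H \text{ and } A(U) \not\leqslant H \}) = \tr(\pi(g)(1-P_U)) = 0;
\]
and Lemma \ref{L:mult} shows that
\[
\nu(\{ H \mid A(U), A(V) \leqslant H \}) = \tr(P_UP_V) = \tr(P_{U \cup V})
= \nu(\{ H \mid A(U \cup V) \leqslant H \}).
\]
Thus for a.e.\ $H$, the family of compact open sets $U$ with $A(U) \leqslant H$ covers
$X \smallsetminus \Fix(H)$ and is closed under finite unions. By compactness, this implies
\eqref{E:zheng}. By Lemma \ref{L:sparse}, either $\Fix(H)$ is sparse, or else $\Fix(H) = X$ and
$H = 1$. This proves (a). Part (b) follows from Proposition \ref{P:process}, since we can always
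take $L = \Lambda_K$.

Under the hypothesis of (c), we have that $\Lambda_K = Q$ almost surely, and $A$ acts trivially
on the coordinate $L$. By Proposition \ref{P:process}, applied to the group $A$, the measure
$m = m_{\lambda,(\mu_i)}$ is $A$-ergodic. For each Borel set $E \subseteq \Sub_Q$, the measure
$\mathbb{P}[\,K \in \cdot\,,\ L \in E\,]$ is $A$-invariant and dominated by $m$, and so is a
multiple of $m$. Thus $K$ and $L$ are independent. Moreover, for any product of $m$ with an IRS
of $Q$, each $A$-invariant event depends only on $L$, up to a null set. Hence such a product is
$G$-ergodic if and only if the IRS of $Q$ is ergodic. This completes the proof of Theorem
\ref{T:irs}.

\begin{proof}[Proof of Corollaries \ref{C:zheng} and \ref{C:free}]
Suppose that $\cG$ is essentially free. By Lemma \ref{L:field}, the traces correspond to the
invariant Radon measures, with $t(g-1) = -\lambda(X \smallsetminus \Fix(g))$. So Theorem
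\ref{T:char} gives the list of characters in Corollary \ref{C:free}. By Theorem \ref{T:irs}, the
ergodic IRS's $\nu \neq \delta_1$ of $A$ are the stabilizer distributions of the measures
$m_{\lambda,(\mu_i)}$; and for these,
$\chi_\nu(g) = e^{-\lambda(X \smallsetminus \Fix(g))} \prod_i \mu_i(\Fix(g))$. This proves
Corollary \ref{C:free} and one direction of Corollary \ref{C:zheng}.

Now suppose that $X$ is compact and that $I_x \neq 1$ on a set of positive measure for some
invariant probability measure $\mu$. The image of $\mu$ under
$x \mapsto A(X \smallsetminus \{x\})$ is an IRS for which $L \neq \Lambda_K$ with positive
probability. The same is then true of one of its ergodic components, which therefore does not
appear in the list of Corollary \ref{C:zheng}.
\end{proof}

\section{A simple locally finite example} \label{S:example}

Let $k_n \geq 3$ satisfy $\sum 1/k_n < \infty$, and let $\mu$ be the uniform product measure on
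$X = \prod_n [k_n]$. For each $w \in X_n$, define an involution $a_w$ of $X$ as follows. If $x$
extends $w$ and there exists $j > n$ with $x_j \in \{0,1\}$, then $a_w$ replaces the first such
$x_j$ by $1 - x_j$; and $a_w$ fixes all other points. Let $F_n$ be the group generated by
$\Sym(X_n)$ and these involutions, so that $F_n \cong (\mathbb{Z}/2) \wr \Sym(X_n)$. Since $a_w$
is the product of the transposition of $w0$, $w1$ and the involutions $a_{wj}$ with $j \geq 2$,
we have that $F_n \leqslant F_{n+1}$.

Let $\cG$ be the groupoid of germs of $\bigcup_n F_n$. Its orbits are the tail equivalence
classes, and $\mu$ is its only invariant probability measure. By compactness,
$F = \bigcup_n F_n$; and so $A$ is a simple locally finite group. If $x_n \geq 2$ for all but
finitely many $n$, then $I_x \cong \mathbb{Z}/2$ is generated by the germ of $a_w$, for any long
enough initial segment $w$ of $x$. By the Borel-Cantelli lemma, this is the case for
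$\mu$-a.e.\ $x$. In particular, $\cG$ is not essentially free.

Let $u(g)$ and $v(g)$ be the measures of the sets of fixed points of $g$ at which the germ of $g$
is trivial and nontrivial, respectively. For each binary linear code
$C \leqslant (\mathbb{Z}/2)^k$, where $k \geq 0$, let $\nu_C$ be the law of
\[
\{\, g \in A \mid gx_i = x_i \text{ for all } i \text{ and }
([g]_{x_1}, \dots, [g]_{x_k}) \in C \,\},
\]
where $x_1, \dots, x_k$ are independent points of law $\mu$. Two codes are {\em equivalent\/} if
they differ by a permutation of the coordinates, and $|c|$ denotes the Hamming weight of a word
$c$.

\begin{Prop} \label{P:codes}
The ergodic IRS's of $A$ are $\delta_1$ and the measures $\nu_C$; and $\nu_C = \nu_{C'}$ if and
only if $C$ and $C'$ are equivalent. The indecomposable characters of $A$ are $\chi_{\reg}$ and
the functions $(u+v)^p(u-v)^q$ with $p, q \in \mathbb{N}$. Furthermore,
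\begin{equation} \label{E:mac}
\chi_{\nu_C} = \sum_{c \in C} u^{k-|c|}\,v^{|c|}
= \frac{1}{|C^\perp|} \sum_{c \in C^\perp} (u+v)^{k-|c|}\,(u-v)^{|c|}.
\end{equation}
\end{Prop}

\begin{proof}
By Lemma \ref{L:trans} and Kolmogorov's zero-one law, $A$ acts ergodically on
$(X^k,\mu^{\otimes k})$, and so each $\nu_C$ is ergodic. Conversely, let $(K,L)$ be an ergodic
pair. By Theorem \ref{T:irs}, $K$ consists of $k$ independent points of law $\mu$, for some $k$;
and by ergodicity, $L \leqslant (\mathbb{Z}/2)^K$ is almost surely equivalent to a fixed code
$C$. Choose uniformly among the enumerations of $K$ which identify $L$ with $C$. The law of this
enumeration is $A$-invariant and absolutely continuous with respect to $\mu^{\otimes k}$, and so
equals $\mu^{\otimes k}$. Thus the IRS is $\nu_C$. The class of $C$ can be recovered from
$\nu_C$, because a subgroup determines its pair.

By Lemma \ref{L:field} and the ergodicity of $\mu$, a tracial state is determined by the constant
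value in $[-1,1]$ which $\zeta_x$ takes on the generator of $I_x$. So there are two extreme
tracial states, which restrict to $u \pm v$ on $A$; and Theorem \ref{T:char} applies. The first
equality in \eqref{E:mac} is clear, and the second is the MacWilliams identity.
\end{proof}

By \eqref{E:mac} and the uniqueness of the decomposition into indecomposable characters,
$\chi_{\nu_C}$ is decomposable unless $C = (\mathbb{Z}/2)^k$, and the indecomposable character
$u - v$ is not associated with any IRS. Finally, the codes
$\langle 110000, 001100, 000011 \rangle$ and $\langle 110000, 101000, 111111 \rangle$ are
inequivalent but have the same weight enumerator. Hence they give distinct ergodic IRS's of $A$
with the same associated character.

\end{document}
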